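\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\G}{\Gamma}
\newcommand{\R}{\mathbb R}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\val}{val}

\title{The rapid decay property in rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that uniform lattices in semisimple groups whose simple factors have rank at most two have the rapid decay property, and hence satisfy the Baum--Connes conjecture. This is a special case of a theorem on CAT(0) groups which also covers Wise's group.
\end{abstract}

\maketitle

A finitely generated group $\G$ has the \emph{rapid decay property} (RD) if, for some polynomial $P$, the inequality
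\[
\|f*g\|_2\le P(r)\|f\|_2\|g\|_2
\]
holds for all $f,g\in\mathbb C\G$ with $f$ supported in the ball $B_r$ of a word metric. Among groups acting properly and cocompactly on CAT(0) spaces, it is known in particular for:
\begin{itemize}
\item $\tilde A_2$ buildings \cite{RRS} (see also \cite{Ta,BN}), the symmetric spaces of type $A_2$ \cite{L1,Ch}, and their products with rank one spaces \cite{Ch};
\item cube complexes \cite{CR}, complexes of equilateral triangles \cite{BP1}, and the complex of Wise's non-Hopfian group \cite{Wi,BP2}. Many other graphs of groups are treated in \cite{CG}.
\end{itemize}

Valette's conjecture \cite{Va} predicts RD for all uniform lattices in semisimple groups, and Barr\'e and Pichot ask in \cite{BP1} which CAT(0) complexes give RD. We treat rank two, under the following covering condition on a metric space $X$.

\begin{itemize}
\item[(N)] There is a constant $N$ such that, for each $t\ge1$, one can attach to every $x\in X$ a probability measure $\nu_x$ on $B(x,Nt)$ in such a way that, for each ball $B$ of radius $t$, the measures $\nu_x$, $x\in B$, are all bounded above by a single measure of mass at most $N$.
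\end{itemize}
No equivariance is required. Finite Assouad--Nagata dimension implies (N).

\begin{theorem}\label{main}
Let $X=X_1\times\dots\times X_k$ be a product of proper CAT(0) spaces, none of which contains an isometric copy of $\R^3$, and assume that $X$ satisfies \textup{(N)}. Then every group $\G$ acting properly and cocompactly on $X$, by isometries preserving each factor, has property RD.
\end{theorem}

Lafforgue \cite{L2} proved the Baum--Connes conjecture without coefficients for groups with RD acting properly and cocompactly on a CAT(0) space. We verify (N) for the relevant spaces in Section \ref{S-space}, and obtain:

\begin{corollary}\label{cor}
The following groups have property RD and satisfy the Baum--Connes conjecture without coefficients:
\begin{enumerate}
\item uniform lattices, irreducible or not, in finite products of almost simple algebraic groups of rank at most two over local fields, archimedean or not;
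\item groups acting properly and cocompactly on a locally finite Euclidean building of dimension two, exotic or not;
\item Wise's group $\langle a,b,c,s,t\mid c=ab=ba,\ c^2=sas^{-1}=tbt^{-1}\rangle$.
\end{enumerate}
\end{corollary}

The proof of Theorem \ref{main} measures the failure of RD by the entropy of a random triangle. We reflect a nearly extremal triangle around one vertex, obtaining a fan of $m$ triangles. We then cut the fan into $m-1$ triangles and a small remainder, without losing entropy or creating area. This contradicts extremality.

\begin{remark}
\begin{enumerate}
\item Item (3) of the corollary is the theorem of \cite{BP2}. To my knowledge, the irreducible types $B_2$, $BC_2$ and $G_2$ were open. They include the uniform lattices of $\mathrm{Sp}_4(\R)$, $\mathrm{SO}(2,n)$, $\mathrm{SU}(2,n)$, $G_2(\R)$ and $\mathrm{Sp}_4(\mathbb Q_p)$.

\item Valette's conjecture is not settled here for simple factors of rank three or more, where we obtain only the weaker inequality of Section \ref{S-higher}. Nor have I been able to remove (N). Finiteness of the asymptotic dimension is open even for two-dimensional CAT(0) groups \cite[Question 5.1]{BCGO}.

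\item Several ingredients are borrowed. Doubling is the $T^*T$ argument of \cite{RRS}, in the form of the conditionally independent copies of \cite{ZY}. Trimming descends from the retraction and centroid arguments of \cite{L1,CR,Sa}. The duality between convolution inequalities and entropy is that of \cite{CC}, and the use of an extremal random configuration was suggested by \cite{GGMT}.
\end{enumerate}
\end{remark}

The first four sections prepare the proof, which is completed in Section \ref{S-RD}. What we establish there is a bound on the loss from one scale to the next (Theorem \ref{increments}).

\section{Properties of the space}\label{S-space}

We give $X$ the metric $d=\sum d_i$. The constants $c_0,c_1,\dots$ depend only on $X$ and $\G$.

Let $Y$ be an asymptotic cone of a factor $X_i$. It is a complete CAT(0) space, and we write $K(E)$ for the closed convex hull of $E\subset Y$. Since $X_i$ is cocompact and has no $3$-flat, $Y$ contains no bi-Lipschitz image of a compact subset of $\R^3$ of positive measure (\cite{Kl}; see \cite[Definition 1.1 and \S3]{We}). So every integral $3$-current \cite{AK} in $Y$ vanishes. A compactly supported integral $2$-cycle bounds its cone, and therefore vanishes too.

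It follows that a closed geodesic polygon $V$ in $Y$ bounds a \emph{unique} compactly supported integral $2$-current $\Delta(V)$. This is the only use of the hypothesis on flats. The current $\Delta(V)$ is the cone from a vertex, so it is carried by $K(V)$. By uniqueness, it is additive when $V$ is cut along a diagonal, and natural under isometries of $K(V)$. We write $\|\Delta(V)\|$ for its mass measure. For a triangle of perimeter $p$ the total mass is at most $c_0p^2$.

The first lemma is a form of Besicovitch's inequality.

\begin{lemma}\label{bes}
Let $V$ be a triangle in $Y$, let $U_1,U_2,U_3$ be closed sets containing its three sides respectively, and put $\alpha=\|\Delta(V)\|(Y\setminus\bigcup U_j)$. If $t>c_1\sqrt\alpha$, some point of $K(V)$ is at distance $<t$ from each $U_j$.
\end{lemma}

\begin{proof}
Suppose not, and put $u_j=\min(t,d(\cdot,U_j))$. Then $\sum u_j\ge t$ on $K(V)$, so $\phi=(u_1,u_2,u_3)/\sum u_j$ is an $O(1/t)$-Lipschitz map from $K(V)$ to the standard triangle. It sends $U_j$ into the $j$-th edge. Hence $\phi_\#\Delta(V)$ is the standard triangle up to sign, and the part of $\Delta(V)$ in $\bigcup U_j$ contributes nothing to it. Comparing masses gives $1=O(\alpha/t^2)$, which is false for $c_1$ large.
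\end{proof}

\begin{lemma}\label{advance}
Let $ABC$ be a triangle in $Y$ of perimeter at most $p$, and put $h=d(A,[B,C])$. For every $q\in K(A,B,C)$,
\[
d(q,B)+d(q,C)\le d(A,B)+d(A,C)-4(h/p)^2\,d(q,A).
\]
\end{lemma}

\begin{proof}
Put $e=d(A,B)+d(A,C)-d(B,C)$. In the comparison triangle, the bisector from $A$ has squared length at most $pe/4$, so $h^2\le pe/4$. The convex function $d(\cdot,B)+d(\cdot,C)+(e/p)\,d(\cdot,A)$ is at most $d(A,B)+d(A,C)$ at the three vertices, hence on their hull.
\end{proof}

We turn to (N), which passes to products and is invariant under quasi-isometry. Suppose that $X$ has finite Assouad--Nagata dimension. For each $t$ it then has a cover by sets of diameter $O(t)$, with every $t$-ball meeting boundedly many of them. Mark a point in each set, and let $\nu_x$ be the Dirac mass at the marked point of a set containing $x$. This gives (N). Symmetric spaces of noncompact type and Euclidean buildings have finite Assouad--Nagata dimension \cite{LS}, which accounts for items (1) and (2) of Corollary \ref{cor}. The next lemma accounts for item (3).

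\begin{lemma}
The CAT(0) complex of Wise's group satisfies \textup{(N)}.
\end{lemma}

\begin{proof}
The complex consists of Euclidean planes joined by strips of width $1$ in the pattern of the Bass--Serre tree. The strips meet each plane along lines of three directions. It suffices to treat points lying in the planes.

Fix an end of the tree. The \emph{exit line} of a plane is the line along which the strip leading to this end is attached. Let $\gamma_x$ be the unit speed path which runs from $x$ orthogonally to the exit line, crosses the strip orthogonally, and starts again. It visits planes $F_0,F_1,\dots$. Let $\tau_j(x)$ be the time between its arrivals in $F_j$ and in $F_{j+1}$.

Take $x,y\in F_0$. For $j\ge1$ both paths enter $F_j$ along the same line. If this line is parallel to the exit line, then $\tau_j(x)=\tau_j(y)$ and the distance between the entry points is preserved. Otherwise $|\tau_j(x)-\tau_j(y)|$ is at most this distance, which then shrinks by a definite factor. Therefore
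\begin{equation}\label{times}
|\tau_j(x)-\tau_j(y)|\le\lambda_j\,d(x,y),\qquad \textstyle\sum_j\lambda_j=O(1),
\end{equation}
where the $\lambda_j$ depend only on $F_0$. Crossing a strip orthogonally changes the later arrival times by $1$. So there is $L\ge1$ such that $\gamma_y$ reaches any plane $F$ that it visits by time $L\,d(y,F)$.

Put $M=L(L+1)$. To define $\nu_y$, choose $u$ uniformly in $[Mt,2Mt]$, let $F$ be the last plane reached by $\gamma_y$ by time $u$, and choose a uniform point of $F\cap B(y,3Mt)$. This set has area at least $\pi t^2$.

Fix $x$, let $F_j$ be the planes of $\gamma_x$, and let $F_J$ be the last one reached by time $Lt$. If $d(x,y)\le t$, the first plane common to $\gamma_x$ and $\gamma_y$ meets $[x,y]$. So $\gamma_y$ visits $F_J$, and does so by time $Mt$. Hence $F=F_j$ for some $j\ge J$ such that $\gamma_x$ reaches $F_j$ by time $L(2M+1)t$. By \eqref{times}, applied in $F_J$, the probability that $F=F_j$ is at most
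\[
w_j=\min\bigl(1,\ \tau_j(x)/Mt+O(\lambda_j)\bigr).
\]
These numbers do not depend on $y$, and their sum over the relevant $j$ is bounded. Thus $\nu_y$ is at most the sum of $w_j/\pi t^2$ times Lebesgue measure on $F_j\cap B(x,4Mt)$, a measure of bounded mass.
\end{proof}

\section{Entropy of random triangles}\label{S-entropy}

We regard elements of $\G$ as points of $X$ through an orbit map, and we push the measures in (N) to $\G$ by a nearest point map. Balls in $\G$ are finite and grow at most exponentially.

A \emph{random tuple} is a finitely valued random tuple of elements of $\G$, taken up to simultaneous left translation. Its Shannon entropy is denoted $H(U)$. In particular \emph{a single point has entropy zero}. We write $UV$ for concatenation and put
\[
H(U|V)=H(UV)-H(V),\qquad I(U;V)=H(U)-H(U|V).
\]
After translating one entry of $V$ to the identity, $H(U|V)$ is an ordinary conditional entropy. So the usual inequalities hold whenever all the conditions share an entry. Conditional independence is understood in the same way.

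\begin{definition}
The \emph{defect} of a random triple is
\[
D(ABC)=2H(ABC)-H(AB)-H(BC)-H(CA).
\]
We denote by $\Phi(s)$ the supremum of the defects of random triples of diameter at most $s$.
\end{definition}

The function $\Phi$ is nondecreasing, and $0\le\Phi(s)=O(s+1)$. Put $\delta_j=\Phi(2^{j+1})-\Phi(2^j)$.

\emph{Until the end of Section \ref{S-fans} we assume, for a contradiction, that the sequence $(\delta_j)$ is unbounded.} Given $n$, choose $j'$ with $\delta_{j'}\ge n$, and let $j_n$ maximize $\delta_j2^{-3j/2}$ over $j\ge j'$. Put $s_n=2^{j_n}$ and $\mu_n=\delta_{j_n}$. Both tend to infinity, and summing a geometric series gives
\begin{equation}\label{scale}
\Phi(2s_n)-\Phi(s_n)=\mu_n,\qquad \Phi(\lambda s_n)-\Phi(s_n)\le2\lambda^{3/2}\mu_n\quad(\lambda\ge0).
\end{equation}
Fix a nonprincipal ultrafilter $\omega$, and let $Y_i$ be the asymptotic cone of $X_i$ at the scales $s_n$.

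\section{Labelled polygons and their envelopes}\label{S-polygons}

A \emph{term} is a formal expression obtained from the entries of a tuple by repeatedly taking midpoints. Consider a sequence $U=(U_n)$ of random tuples of fixed length and of diameter $O(s_n)$. We call it \emph{settled} if, for all terms $\tau,\tau'$ and all $i$, the number $\lim_\omega d_i(\tau,\tau')/s_n$ does not depend on the outcomes chosen for the $U_n$. The convergence is then uniform over the outcomes.

Any choice of outcomes, translated near the base point, gives a tuple in each $Y_i$. Its hull $K_i(U)$ is the closure of the set of terms. So for settled $U$ these hulls, marked by the terms, are well defined up to isometry. We call them the \emph{shape} of $U$, and we call $K(U)=\prod K_i(U)$ its \emph{envelope}.

\begin{lemma}[Settling]\label{settle}
Let $U$ be a sequence of random tuples of fixed length and diameter $O(s_n)$, and let $E$ be a fixed linear combination of entropies of subtuples. One can condition each $U_n$ on an event so that $U$ becomes settled and $E$ decreases by at most $o(\mu_n)$. Subtuples which were settled keep their shapes.
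\end{lemma}

\begin{proof}
Enumerate the quantities $d_i(\tau,\tau')/s_n$, and classify the outcomes by the first $l_n$ of them, up to $1/l_n$. Let $l_n\to\infty$ so slowly that the number $J_n$ of classes satisfies $\log J_n=o(\mu_n)$. Conditioning on the class changes each entropy by at most $\log J_n$ on average. Keep a class for which $E$ is largest.
\end{proof}

\begin{definition}
A \emph{polygon} $P$ with $r\ge3$ sides is a settled sequence $(V,(S_e))$, where $V$ is a cyclically ordered $r$-tuple of vertices and, for each side $e$, the \emph{label} $S_e$ is a tuple containing the two endpoints of $e$. Its \emph{defect}, \emph{value} and \emph{area} are
\begin{gather*}
D(P)=2H(V)-\sum_eI(V;S_e),\qquad
\val(P)=\lim_\omega\frac{D(P_n)-(r-2)\Phi(s_n)}{\mu_n},\\
a(P)=\sum_i\|\Delta_i(V)\|\Bigl(Y_i\setminus\bigcup_eK_i(S_e)\Bigr),
\end{gather*}
where $\Delta_i(V)$ is the filling of $V$ in $Y_i$.
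\end{definition}

These quantities depend only on the laws and shapes of the separate pairs $(V,S_e)$. We may therefore begin any construction by resampling the labels independently given $V$, provided that we settle at the end.

For a triangle $T$, let $p(T)$ be the sum of its perimeters in the $Y_i$. We have
\begin{equation}\label{tri}
D(T)=\sum_eH(V|S_e)-H(V),
\end{equation}
which is at most $D(V)$, since $S_e$ contains the endpoints of $e$. By \eqref{scale},
\begin{equation}\label{upper}
\val(T)\le2p(T)^{3/2},\qquad\text{and also}\qquad a(T)\le c_0p(T)^2.
\end{equation}
Values may be $-\infty$. Lemma \ref{cut} below shows inductively that they are never $+\infty$.

\begin{lemma}[Doubling]\label{double}
Let $e$ be a side of a polygon $P$. There is a polygon $P'$, whose vertices form two copies of the shape of $V$ glued along $e$, with $\val(P')\ge2\val(P)$ and $a(P')\le2a(P)$.
\end{lemma}

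\begin{proof}
Let $V,V'$ be independent copies of $V$ given $S=S_e$. Sample each remaining label given its own copy, independently of everything else. Then
\[
H(VV')\ge H(V)+H(V'|VS)=2H(V)-I(V;S).
\]
Moreover $I(VV';S_f)=I(V;S_f)$ for each remaining label $S_f$ of $V$, and likewise for $V'$. So $D(P')\ge2D(P)$. Settle the whole tuple, including $S$. Since $P'$ has $2r-2$ sides, the inequality on values follows.

The tuples $VS$ and $V'S$ have the same shape. So an isometry $K_i(VS)\to K_i(V'S)$ sends $V$ to $V'$ and fixes $K_i(S)$ pointwise. Hence $\Delta_i(V)$ and $\Delta_i(V')$ have the same restriction to $K_i(S)$, and the filling $\Delta_i(V)-\Delta_i(V')$ of $P'$ has no mass there. Elsewhere its mass is at most the sum of the two masses. This gives the inequality on areas.
\end{proof}

\begin{lemma}[Cutting]\label{cut}
A diagonal of a polygon $P$ cuts it into polygons $P_1,P_2$ with
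\[
\val(P_1)+\val(P_2)\ge\val(P),\qquad a(P_1)+a(P_2)\le a(P).
\]
The shapes of the pairs $(V,S_e)$ are unchanged, and in each piece the label of the diagonal contains all the vertices of the other piece.
\end{lemma}

\begin{proof}
Make the labels independent given $V$. For $j=1,2$ let $V_j$ be the vertices of the $j$-th piece, $E_j$ its old sides, and $W_j$ the tuple formed by $V_j$ and the $S_e$, $e\in E_j$. Old sides keep their labels. The diagonal is labelled $W_2$ in $P_1$, and $W_1$ in $P_2$.

By conditional independence,
\begin{align*}
H(V_1|V_2)-H(V_1|W_2)&=H\bigl((S_e)_{e\in E_2}\,\big|\,V_2\bigr)-\sum_{e\in E_2}H(S_e|V)\\
&\le\sum_{e\in E_2}\bigl(I(V;S_e)-I(V_2;S_e)\bigr).
\end{align*}
The same holds with the indices exchanged. Also
\[
D(P_1)=H(V_1)+H(V_1|W_2)-\sum_{e\in E_1}I(V_1;S_e),
\]
and similarly for $P_2$. Adding, and using $H(V_2)+H(V_1|V_2)=H(V)$ together with its mirror image, we get $D(P_1)+D(P_2)\ge D(P)$. Settle with respect to the left side. This gives the inequality on values.

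The set $K_i(W_2)$ carries $\Delta_i(V_2)$ and contains $K_i(S_e)$ for $e\in E_2$. So $a(P_1)$ is the sum over $i$ of the $\|\Delta_i(V)\|$-measures of the sets
\[
K_i(V_1)\setminus\Bigl(K_i(W_2)\cup\bigcup_eK_i(S_e)\Bigr).
\]
These sets lie in $K_i(W_1)$, so they are disjoint from the corresponding sets for $P_2$. This gives the inequality on areas.
\end{proof}

Condition (N) enters the proof of Theorem \ref{main} only through the next lemma.

\begin{lemma}[Trimming]\label{trim}
Let $T$ be a triangle with vertices $V=(A,B,C)$, let $t>0$, and let $q_A,q_B,q_C\in K(V)$. Assume that each of these points is at distance $<t$ from the envelopes of both labels adjacent to the corresponding vertex. Then there is a triangle $T'$ with $\val(T')\ge\val(T)$, $a(T')\le a(T)$ and
\[
p(T')\le d(q_A,q_B)+d(q_B,q_C)+d(q_C,q_A)+c_2t.
\]
\end{lemma}

\begin{proof}
Choosing a term in each factor, we find a point $x_n\in X$, determined by $V_n$, whose limit is within $t$ of $q_A$. Translate $A$ to the identity, and draw a new vertex $A'$ from the measure $\nu_{x_n}$ at scale $2ts_n$. Draw $B'$ and $C'$ in the same way. The three draws are independent of each other and of the labels, given $V$. Put $V'=(A',B',C')$. The bound on the perimeter is clear.

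Let $S_A$ be the label opposite to $A$, and label the new side $B'C'$ by $S_A'=(S_A,B',C')$. Do likewise for the other sides.

A label adjacent to $A$ contains $A$. For $\omega$-almost all $n$, it also determines a ball of radius $2ts_n$ containing $x_n$, again by means of terms. By (N), it therefore determines a measure of mass at most $N$ which dominates the law of $A'$. Consequently $S_A$ determines a measure of mass at most $N^2$ which dominates the law of $(B',C')$ given $VS_A$. The mutual information of $(B',C')$ and $V$ given $S_A$ is thus at most $2\log N$, and
\begin{align*}
H(V|S_A)-2\log N&\le H(V|S_A')\\
&=H(A'|S_A')+H(V|A'S_A')-H(A'|V)\\
&\le H(V'|S_A')+H(A|V'BC)-H(A'|V).
\end{align*}
Sum over the three vertices. The terms $H(A|V'BC)$ add up to at most $H(V|V')$, by the chain rule, and the terms $H(A'|V)$ add up to $H(V'|V)$. Since $H(V|V')-H(V'|V)=H(V)-H(V')$, formula \eqref{tri} gives $D(T')\ge D(T)-6\log N$. Now settle, and recall that $\mu_n\to\infty$.

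Finally, $\Delta_i(V')-\Delta_i(V)$ is the sum of the fillings of three quadrilaterals such as $BB'C'C$. Each is carried by the hull of a new label, and these hulls contain the old ones. So $a(T')\le a(T)$.
\end{proof}

By Lemma \ref{bes}, applied in each factor, the hypothesis of Lemma \ref{trim} holds with $q_A=q_B=q_C$ as soon as $t>kc_1\sqrt{a(T)}$. Hence:

\begin{lemma}\label{small}
For every triangle $T$ and every $\rho>c_3\sqrt{a(T)}$ there is a triangle $T'$ with $\val(T')\ge\val(T)$, $a(T')\le a(T)$ and $p(T')\le\rho$.
\end{lemma}

\section{Reduction of fans}\label{S-fans}

\begin{lemma}\label{reduction}
Every triangle $T$ satisfies $\val(T)\le0$.
\end{lemma}

We first need a geometric fact about fans. It says that one of the triangles of a long fan is almost covered by the hulls of the rim and of the two remaining parts.

\begin{lemma}\label{fan}
Let $A,B_0,\dots,B_m\in Y_i$ be such that each triangle $V_l=(A,B_{l-1},B_l)$ has perimeter at most $p$, where $p>0$. Put
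\[
R=K(B_0,\dots,B_m),\quad K_l^-=K(A,B_0,\dots,B_{l-1}),\quad K_l^+=K(A,B_l,\dots,B_m).
\]
For some $l$, a point of $K(V_l)$ is at distance $<c_4p/\sqrt m$ from each of $R$, $K_l^-$ and $K_l^+$.
\end{lemma}

\begin{proof}
Let $Z_l=K(V_l)\setminus(R\cup K_l^-\cup K_l^+)$. For $l'\ne l$ we have $K(V_{l'})\subset K_l^-\cup K_l^+$. So the sets $Z_l$ are disjoint, and the identity
\[
\sum_l\Delta(V_l)=\Delta(A,B_0,B_m)+\Delta(B_0,\dots,B_m)
\]
shows that $\Delta(V_l)$ and $\Delta(A,B_0,B_m)$ agree on $Z_l$. The latter current has mass at most $4c_0p^2$. Hence $\|\Delta(V_l)\|(Z_l)\le4c_0p^2/m$ for some $l$, and Lemma \ref{bes} applies.
\end{proof}

\begin{proof}[Proof of Lemma \ref{reduction}]
Suppose that some triangle has positive value. We use four parameters, chosen in this order: a small $\delta$, a large power of two $m$, a small $\varepsilon\le1/2$, and a small $\eta\le\varepsilon$. The conditions on each involve only the earlier ones and the constants $c_j$.

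Put $w(T)=a(T)^{3/4}+\varepsilon p(T)^{3/2}$, so that $w(T)\le c_5p(T)^{3/2}$. Let $\kappa$ be the supremum of $\val(T)/w(T)$ over triangles of positive value. By \eqref{upper}, $0<\kappa<\infty$. Every triangle satisfies $\val\le\kappa w$, and hence, by Lemma \ref{small},
\begin{equation}\label{areabound}
\val(T)\le\kappa\,(1+c_3^{3/2}\varepsilon)\,a(T)^{3/4}.
\end{equation}

Choose $T$ with $\val(T)\ge(1-\eta)\kappa w(T)>0$, and write $a=a(T)$, $p=p(T)$. Comparing with \eqref{areabound}, and using $\eta\le\varepsilon\le1/2$, we get $0<p\le c_6\sqrt a$.

Fix a vertex $A$ of $T$, and double $\log_2m$ times, always along a side containing $A$. This produces a polygon $P$ with vertices $A,B_0,\dots,B_m$ such that
\[
\val(P)\ge m\val(T),\qquad a(P)\le ma,
\]
and each triple $(A,B_{l-1},B_l)$ has the shape of the vertices of $T$, up to order. Put $R_i=K_i(B_0,\dots,B_m)$. There are two cases.

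\smallskip
(1) \emph{We have $d_i(A,R_i)\le\delta p$ for all $i$.} Cut $P$ along $B_0B_m$. One piece is a triangle $E$ with vertices $A,B_0,B_m$, and the label of its side $B_0B_m$ contains all the $B_l$. So $A$ is within $k\delta p$ of the envelopes of all three labels of $E$. Apply Lemma \ref{trim} with the three points equal to $A$ and $t=2k\delta p$. For $\delta$ small, this gives
\[
\val(E)\le\kappa c_5(2kc_2\delta p)^{3/2}\le\tfrac18\kappa a^{3/4}.
\]
Cut the other piece into $m-1$ triangles. Their areas $a_j$ add up to at most $ma$, so by concavity
\[
\sum_ja_j^{3/4}\le(m-1)^{1/4}(ma)^{3/4}\le(m-\tfrac14)\,a^{3/4}.
\]
Apply \eqref{areabound} to these triangles, add the values, and divide by $\kappa a^{3/4}$. We obtain
\[
(1-\eta)m\le(1+c_3^{3/2}\varepsilon)(m-\tfrac14)+\tfrac18 .
\]
This is false when $\varepsilon$ is small compared with $1/m$.

\smallskip
(2) \emph{We have $d_i(A,R_i)>\delta p$ for some $i$.} Put $t=c_4p/\sqrt m$, and take $m$ so large that $t\le\delta p/2$ and $c_2t\le\delta^3p$. Lemma \ref{fan}, applied in $Y_i$, gives an index $l$ and a point $q_i$. This point is within $t$ of $R_i$, so $d_i(q_i,A)\ge\delta p/2$. Also $d_i(A,[B_{l-1},B_l])>\delta p$. Let $q$ be the point with $i$-th coordinate $q_i$ and the other coordinates those of $A$. By Lemma \ref{advance}, the triple $(q,B_{l-1},B_l)$ has perimeter at most $(1-2\delta^3)p$.

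Cut $P$ along all its diagonals $AB_j$, beginning with $AB_{l-1}$ and $AB_l$ (when these are diagonals). We obtain triangles $T_1,\dots,T_m$ of perimeter $p$, with total value at least $m\val(T)$ and total area at most $ma$. The labels of $T_l$ adjacent to $A$ contain $A,B_0,\dots,B_{l-1}$ and $A,B_l,\dots,B_m$ respectively, and each of these tuples has its original shape jointly with the vertices of $T_l$. So $q$ is at distance $<t$ from both envelopes.

Apply Lemma \ref{trim} to $T_l$ with the points $q,B_{l-1},B_l$. This replaces $T_l$ by a triangle of perimeter at most $(1-\delta^3)p$, with no smaller value and no larger area. Summing the inequality $\val\le\kappa w$ over the $m$ triangles, and using concavity, we find
\[
(1-\eta)\,m\,w(T)\le m\,w(T)-\varepsilon\delta^3p^{3/2}.
\]
Since $w(T)\le c_5p^{3/2}$, this is false when $\eta<\varepsilon\delta^3/(c_5m)$.
\end{proof}

\section{Deducing the rapid decay property}\label{S-RD}

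We now drop the assumption made in Section \ref{S-entropy}.

\begin{theorem}\label{increments}
Under the hypotheses of Theorem \ref{main}, the sequence $\Phi(2^{j+1})-\Phi(2^j)$ is bounded. In particular $\Phi(s)=O(\log(2+s))$.
\end{theorem}

\begin{proof}
Otherwise Sections \ref{S-entropy}--\ref{S-fans} apply. Choose random triples of diameter at most $2s_n$ and defect at least $\Phi(2s_n)-1$. Label each side by its two endpoints, and settle. By \eqref{scale} the resulting triangle has value at least $1$, contrary to Lemma \ref{reduction}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The orbit metric is quasi-isometric to a word metric, so we may use it to define $B_r$. Let $f,g\ge0$ be unit vectors of $\ell^2\G$ supported in $B_r$. Put $Z=\|f*g\|_2$ and $h=f*g/Z$. Give the triple $(A,B,C)=(1,x,xy)$ the probability $f(x)g(y)h(xy)/Z$. Then
\[
H(ABC)=\log Z-\mathbb E\log f(x)-\mathbb E\log g(y)-\mathbb E\log h(xy).
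\]
Since $f^2$ is a probability distribution, Gibbs' inequality gives $H(AB)\le-2\,\mathbb E\log f(x)$, and likewise for $g$ and $h$. Hence $2\log Z\le D(ABC)\le\Phi(2r)$. Taking absolute values, we conclude from Theorem \ref{increments} that there are constants $b,b'$ with
\[
\|f*g\|_2\le b(1+r)^{b'}\|f\|_2\|g\|_2
\]
whenever both $f$ and $g$ are supported in $B_r$.

To remove the restriction on $g$, put $f_0=f$ and $f_{j+1}=f_j^**f_j$. Then $\|f_{j+1}\|_2\le b(1+2^jr)^{b'}\|f_j\|_2^2$. The norm of convolution by $f$ equals $\lim_j\|f_j\|_2^{2^{-j}}$, so it is at most
\[
\|f\|_2\prod_{j\ge0}\bigl(b(1+2^jr)^{b'}\bigr)^{2^{-j-1}}\le b\,2^{b'}(1+r)^{b'}\|f\|_2.\qedhere
\]
\end{proof}

\section{An inequality in higher rank}\label{S-higher}

In rank three or more, fillings are no longer unique, and the area estimate of Lemma \ref{cut} is not available. Entropy still gives an estimate lying between the trivial $\ell^1$ bound and RD. It applies to uniform lattices of every rank.

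\begin{proposition}
Let $\G$ act properly and cocompactly on a proper CAT(0) space of geometric dimension $m\ge1$ which satisfies \textup{(N)}, and put $q=2m/(2m-1)$. There is a polynomial $P$ such that $\|f*g\|_2\le P(r)\|f\|_q\|g\|_2$ for all $f,g\in\mathbb C\G$ with $f$ supported in $B_r$.
\end{proposition}

\begin{proof}
We may assume $r\ge2$. After inversion, it suffices to bound $Z=\sum_{B,C}g(B)f(B^{-1}C)h(C)$ for $f,g,h\ge0$ with $\|f\|_q=\|g\|_2=\|h\|_2=1$.

We first localize. Let $\beta_x$ be the least measure dominating the $\nu_y$, $y\in B(x,r)$, at scale $r$. If $d(B,C)\le r$, then $\sum_z(\beta_B(z)\beta_C(z))^{1/2}\ge1$. Replace $g,h$ by the functions $x\mapsto g(x)\beta_x(z)^{1/2}$ and $x\mapsto h(x)\beta_x(z)^{1/2}$, and sum over $z$. At the cost of a factor $N$, we may thus assume that $g$ and $h$ are supported in a ball of radius $O(r)$ about $A=1$.

Give $(A,B,C)$ the probability $g(B)f(B^{-1}C)h(C)/Z$. Put $v=H(BC)$ and $J=2v-H(B|AC)-H(C|AB)$. Gibbs' inequality now gives $2\log Z\le v/m-J$.

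Let $A_*=(A_1,\dots,A_m)$ be independent copies of $A$ given $BC$. The barycentric simplex with vertices $B,C,A_1,\dots,A_m$ has dimension $m+1$, so its image is covered by the images of its facets \cite[\S4]{Kl}. By the Knaster--Kuratowski--Mazurkiewicz lemma, these images have a common point. Let $Q\in\G$ be an orbit point nearest to it, chosen as a function of the tuple. Each facet is an $O(r)$-Lipschitz image of a simplex, so $Q$ has entropy $O(\log r)$ given any $m+1$ of the $m+2$ vertices. By conditional independence,
\[
H(Q|BC)\le\sum_jH\bigl(Q\,\big|\,BC(A_l)_{l\ne j}\bigr)=O(\log r),
\]
and $2v-mJ\le H(B|CA_*)+H(C|BA_*)$. Up to $O(\log r)$, this last sum is at most
\[
H(B|CQ)+H(C|BQ)\le H(BC|Q)=v+H(Q|BC).
\]
Hence $v-mJ\le O(\log r)$, and $\log Z\le O(\log r)$.
\end{proof}

\end{document}
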